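\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\cL{\mathcal{L}}
\newcommand\cD{\mathcal{D}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\tA{\widetilde A}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Restriction for variable phases]{The restriction conjecture for variable definite phases and their cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an oscillatory integral operator of H\"ormander type with a definite phase obeys the estimates of the restriction conjecture, for all $q>2n/(n-1)$, whenever the phase satisfies Bourgain's condition. This proves the definite case of a conjecture of Guo, Wang and Zhang in all dimensions; they had shown that the condition is necessary. A variable coefficient cone restriction estimate follows. The proof converts Bourgain's condition into an exact quaternionic structure on a space of dimension $3n$.
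\end{abstract}

\maketitle

\section{Introduction}
Fix $n\ge3$, an open set $\mathcal O\subset\R^n\times\R^{n-1}$ and a smooth real phase $\phi$ on $\mathcal O$. For $\mathfrak a\in C_c^\infty(\mathcal O)$ and $\lambda\ge1$ put
$$T_\lambda f(z)=\int e^{i\lambda\phi(z,\xi)}\mathfrak a(z,\xi)f(\xi)\,d\xi .$$
The variable coefficient form of the adjoint restriction estimate is
\begin{equation}\label{eq:main}
\|T_\lambda f\|_{L^q(\R^n)}\le C\lambda^{-n/q}\|f\|_{L^p}.
\end{equation}
Its counterpart for the cone over $\phi$ is
\begin{equation}\label{eq:cone}
\Big\|\int_1^2e^{i\lambda\rho y}\,T_{\lambda\rho}[F(\rho,\cdot)](z)\,d\rho\Big\|_{L^q_{y,z}(\R\times\R^n)}\le C\lambda^{-(n+1)/q}\|F\|_{L^p}.
\end{equation}
When $z=(t,x)$ and $\phi=x\cdot\xi+t|\xi|^2$, these are the estimates for the paraboloid and the light cone. We always assume

\smallskip\noindent
(H1) \emph{$\partial_z\partial_\xi\phi$ has rank $n-1$.}
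\smallskip

\noindent The sets $\{z:\nabla_\xi\phi(z,\xi)=\omega\}$ are then curves, which we call \emph{rays}. Let $\mathcal G=G(z,\xi)\cdot\nabla_z$ be a nonvanishing vector field tangent to them. The curvature condition and \emph{Bourgain's condition}, in the form given in \cite{GWZ}, are

\smallskip\noindent
(H2) \emph{the matrix $\mathcal G\nabla_\xi^2\phi$ is invertible at every point;}

\noindent
(B) \emph{$\mathcal G^2\nabla_\xi^2\phi$ is a scalar multiple of $\mathcal G\nabla^2_\xi\phi$ at every point.}
\smallskip

\noindent We call $\phi$ \emph{definite} if the matrix in (H2) is definite. Condition (B) says that along each ray the Hessian $\nabla_\xi^2\phi$ moves on a straight line.

H\"ormander \cite{Hor} asked whether (H1) and (H2) imply \eqref{eq:main} for $q>\frac{2n}{n-1}$, and proved this in the plane. Bourgain \cite{Bou} showed that the answer is negative in higher dimensions. Guo, Wang and Zhang \cite{GWZ} proved that if (B) fails anywhere, then \eqref{eq:main} fails for some amplitude and some $q>\frac{2n}{n-1}$, even with $p=\infty$. They conjectured that there is no other obstruction.

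\begin{conjecture}[Guo--Wang--Zhang]\label{con}
Under \textup{(H1), (H2)} and \textup{(B)}, the estimate \eqref{eq:main} holds for $p=q>\frac{2n}{n-1}$.
\end{conjecture}

For the light cone, the restriction conjecture was proved by Barcelo \cite{Bar}, Wolff \cite{Wol} and Ou and Wang \cite{OW} for $n=2,3,4$ respectively, and by Shao \cite{Shao} for rotation invariant data in all dimensions. The recent manuscript of OpenAI \cite{OAI} on local smoothing gives the range $q>\frac{2n}{n-1}$ for the sphere and the paraboloid. With the boundary estimate of Chung \cite{Chu} and the slicing theorem of Nicola \cite{Nic}, this settles the light cone too.

For variable phases, Stein \cite{Ste} obtained $q\ge\frac{2(n+1)}{n-1}$. After work of Lee \cite{Lee} and Bourgain and Guth \cite{BG}, Guth, Hickman and Iliopoulou \cite{GHI} found the optimal threshold $2+\frac8{3n}+O(n^{-2})$ for the class of all definite phases. For definite phases satisfying (B), the range in \cite{GWZ} is $q>2+\frac{2.59\ldots}n+O(n^{-2})$. Our main result reaches the conjectured threshold $2+\frac2{n-1}$.

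\begin{theorem}\label{thm}
Conjecture \ref{con} holds for definite phases in all dimensions. For such phases, \eqref{eq:main} and \eqref{eq:cone} hold whenever
$$q>\frac{2n}{n-1},\qquad\frac{n+1}q<\frac{n-1}{p'}.$$
\end{theorem}

Thus, for a definite phase, H\"ormander's question has a positive answer in this range for all amplitudes if and only if (B) holds.

The proof has four steps. First, (B) lets us extend the rays, to any finite order, to complete rational curves. Second, we deform the double covers of these curves. They form a space of dimension $3n$ carrying two anticommuting differentials. Third, we solve a Monge--Amp\`ere type equation on that space, and so majorize a given $L^n$ weight by a plurisuperharmonic function. Fourth, we prove that waves are almost orthogonal with respect to such majorants.

The idea of adjoining two variables to time, so that a conserved current gives an elliptic differential inequality in three variables, is due to OpenAI \cite{OAI}. We know that manuscript only through descriptions in \cite{Tem,Wan}. For straight rays, Proposition \ref{prop:weight} and Lemma \ref{le:current} are our reconstruction of this idea, and we claim no novelty for that case. No result of \cite{OAI} is assumed. The new point is that (B) produces the structure which the idea requires. Our construction follows the pattern of twistor theory \cite{Pen}; see \cite{Gro} for its relation to families of curves. The quaternionic formalism is that of Alesker and Verbitsky \cite{AV}, and the integration by parts follows B\l ocki \cite{Blo}. The final induction on scales is of the kind used for variable coefficient decoupling in \cite{BHS}.

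\begin{remark}
The theorem cannot be reduced to constant coefficients by a change of variables. Nadjimzadah \cite{Nad} found phases satisfying (B) whose rays are not straightened by any diffeomorphism.
\end{remark}

\begin{remark}
We do not prove Conjecture \ref{con} for indefinite phases, where it includes the restriction conjecture for hyperbolic paraboloids. Definiteness is needed for the fourth step. We also do not treat the line $\frac{n+1}q=\frac{n-1}{p'}$.
\end{remark}

Section \ref{sec:not} fixes notation. Sections \ref{sec:normal}--\ref{sec:flat} carry out the four steps, and Section \ref{sec:proof} assembles them.

\section{Notations}\label{sec:not}
Put $m=n-1$ and $q_n=2n/(n-1)$. Most of the paper is devoted to the estimate
\begin{equation}\label{eq:crit}
\|T_\lambda f\|_{q_n}\lesssim\lambda^{-m/2+C\eps}\|f\|_{q_n}.
\end{equation}
Here $\eps>0$ is small and $\lambda$ is large. We set $\kappa=\lambda^{-\eps}$ and let $R\sim\lambda^{\eps^2}$ be a power of $4$. An exponent called $C$ depends only on $n$, so that $\kappa R^C=o(1)$. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $n$, $\eps$, the order of a derivative, and quantitative smoothness and nondegeneracy bounds for $\phi,\mathfrak a$. A quantity is \emph{negligible} if it is $O(\lambda^{-k})$ for every $k$.

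Points of $\R^{3n}=\R^n\times\C^n$ are written $v=(z,Y)$, with $z=(t,x)\in\R\times\R^m$ and $Y=(\tau,y)\in\C\times\C^m$. We also group the coordinates as $v_j=(z_j,Y_j)\in\R^3$, $0\le j\le m$, and write $v_0=(t,\tau)$ and $v'=(x,y)$. A real $n\times n$ matrix acts on $z$ and $Y$ simultaneously. Define
$$\zeta_0(\theta;v)=z+\tfrac12(Y\theta-\bar Y\theta^{-1}),\qquad
\cD_j=\begin{pmatrix}-\partial_{z_j}&2\partial_{\bar Y_j}\\2\partial_{Y_j}&\partial_{z_j}\end{pmatrix}.$$
We use the formula for $\zeta_0$ also with $v_0$ or $v'$ in place of $v$. The matrix coefficients of $\cD_j$ are three anticommuting Hermitian involutions, so $\cD_j^2$ is the Laplacian in $v_j$. For $c=(c_j)\in(\C^2)^n=\C^{2n}$ put
$$\cL^0_cA=\sum_{i,j}c_i^*(\cD_i\cD_jA)c_j .$$

\emph{Harnack's inequality} will mean the following consequence of \cite[Theorem 8.18]{GT}. Suppose that, on a fixed connected open set, $\cL$ has no term of order zero and its coefficients are $C^2$-close to those of the Laplacian. If $0\le A\in C^{1,1}_{\rm loc}$ and $\cL A\le0$, then $\int_KA\lesssim_K\inf_KA$ for each compact subset $K$.

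We also need a fact about the equation
\begin{equation}\label{eq:ode}
k''+k'/s=c^2k,\qquad c\sim R^{-1}.
\end{equation}
The modified Bessel function $I_0$ gives the solution $I_0(cs)\int_{s_0}^s\frac{du}{uI_0(cu)^2}$. It vanishes at $s_0$ and is comparable to $\log(s/s_0)$ for $s,s_0\in[\frac12,4R]$.

\section{First step: a normal form for the rays}\label{sec:normal}
Let $N=N(n,\eps)$ be large and put $\hbar=(\lambda\kappa^2)^{-1}$. In the next lemma, $O(\cdot)$ bounds hold together with all derivatives, uniformly on fixed compact sets.

\begin{lemma}\label{le:normal}
To prove \eqref{eq:crit} it suffices to prove $\|\cT f\|_{L^{q_n}(U)}\lesssim\lambda^{-m/2+C\eps}\|f\|_{q_n}$ for
$$\cT f(z)=\int_{|a|\le1}e^{i\varphi(z,a)/\hbar}f(a)\,da,\qquad U=\{|t-1|\le c_0,\ |x|\le1\},$$
where $0<c_0\le\frac1{20}$ is fixed and $\varphi$ has the following properties.

\textup{(i)} For $|t-1|\le2c_0$ and $|x|,|a|\le2$, we have $\nabla_a\varphi=-b(z,a)$ with $b(z,a)=(x-a)/t+O(\kappa)$. Also $\varphi(z,0)=0$.

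\textup{(ii)} There are $\C^n$-valued maps $\Gamma_\ell(\mu)$, $\Gamma^\infty_\ell(\mu)$ and $g(T,X)$ with real coefficients, where $\ell=(a,b)\in\R^{2m}$. The map $\Gamma$ is a polynomial in $(\mu,\ell)$, the map $\mu^{-1}\Gamma^\infty$ is a polynomial in $(\mu^{-1},\ell)$, and $g$ is a polynomial in $(T,T^{-1},X)$. They satisfy
\begin{gather}
\Gamma_\ell(\mu)=(\mu,a+\mu b)+O(\kappa),\qquad\Gamma_\ell(0)=(0,a),\qquad g=O(\kappa),\notag\\
\Gamma_\ell+g(\Gamma_\ell)=\Gamma_\ell^\infty+O(\kappa^N)\qquad(\mu\in\C\setminus\{0\}).\label{eq:glue}
\end{gather}

\textup{(iii)} Write the curve $\Gamma_\ell$ as a holomorphic graph $X=\gamma_\ell(T)$ over $|T|<500$. The ray $\{z:b(z,a)=b\}$ is a graph over $t$ which differs from $\gamma_\ell$ by $O(\kappa^N)$.
\end{lemma}

\begin{proof}
A partition of unity and a Fourier expansion in $\xi$ remove the amplitude and confine $(z,\xi)$ to a small product neighborhood of a given point. Choose two nearby parallel hyperplanes in $z$-space, transverse to the rays, the second passing through that point. Label the rays by $(\xi,\omega)$. Let $P(\xi,\omega)$ and $P+S$ be the values of $\nabla_\xi^2\phi$ where the ray meets the two hyperplanes. By (H2) and (B), $S$ is definite and
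$$\nabla_\xi^2\phi=P+\nu S,$$
where $\nu$ is a coordinate along the ray.

In the coordinates $(\xi,\omega,\nu)$, differentiation in $\xi_i$ with $z$ fixed is
$$\cX_i=V_i+\nu W_i+f_i\partial_\nu,\qquad V_i=\partial_{\xi_i}+\sum_jP_{ij}\partial_{\omega_j},\qquad W_i=\sum_jS_{ij}\partial_{\omega_j}.$$
These fields commute, and therefore
$$[V_i+\nu W_i,V_j+\nu W_j]+f_iW_j-f_jW_i=0 .$$
Since $m\ge2$ and the $W_j$ are independent, $f_i$ is a polynomial of degree at most two in $\nu$. It vanishes at $\nu=0,1$, because $\cX_i$ does not move $z$. Thus $f_i=\nu(\nu-1)h_i(\xi,\omega)$. The $\cX_i$ now make sense for all $\nu$. They still commute, since this is a polynomial identity in $\nu$. With $\mu=1/\nu$, the fields
$$\mu\cX_i=W_i+\mu V_i-\mu(1-\mu)h_i\partial_\mu$$
are polynomial in $\mu$ and involutive.

Fix a ray $(\xi_0,\omega_0)$. After a linear change of $\xi$, and a change of sign of $\phi$ if needed, $S=I$ on this ray. Let $P_0$ be the value of $P$ there, and define $\ell=(a,b)$ by
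$$\xi=\xi_0+a,\qquad\omega=\omega_0+P_0a-b .$$
At $\ell=0$ we have $V_i=\partial_{a_i}$ and $W_i=-\partial_{b_i}$. Pass to Taylor series in $\ell$. Over the ring $\R[\mu][[\ell]]$, the span of the $\mu\cX_i$ has a basis $M_i$ with $M_ib_j=\delta_{ij}$. By involutivity the $M_i$ commute. Hence
$$\Gamma=\sum_\alpha\frac{(-b)^\alpha}{\alpha!}M^\alpha(\mu,a)$$
is the unique formal first integral equal to $(\mu,a)$ at $b=0$. It has the form $(\mu+O(\ell),a+\mu b+O(\ell^2))$. It equals $(0,a)$ at $\mu=0$, because the $W_i$ annihilate $a$.

In the same way the $\cX_i$ have a first integral $(T',X')$ over $\R[\nu][[\ell]]$ equal to $(\nu,b)$ at $a=0$. We have $X'=b+\nu a+O(\ell^2)$. Since $\nu$ divides $f_i$, also $T'=\nu(1+O(\ell))$. So $\Gamma^\infty=(1/T',X'/T')$ has entries in $\mu\R[\mu^{-1}][[\ell]]$. Define $g$ by
$$(\mu,a)+g(\mu,a)=\Gamma^\infty|_{b=0}.$$
Then $g(T,X)=(O(X),O(X^2))$. Over $\R[\mu,\mu^{-1}][[\ell]]$, the series $\Gamma+g(\Gamma)$ and $\Gamma^\infty$ are first integrals which agree at $b=0$. They are therefore equal.

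Near $(\mu,\ell)=(1,0)$ there is an actual smooth first integral with the same initial values as $\Gamma$, and hence with the same Taylor series. It depends on $z$ alone, and we use it as our coordinate system $(t,x)$ in $z$-space. Now replace $\ell$, $x$, $X$ by $\kappa\ell$, $\kappa x$, $\kappa X$, and truncate all series after degree $N+1$. This gives (ii) and (iii). It also gives (i) for
$$\varphi(z,a)=\kappa^{-2}\big[\phi(z,\xi_0+\kappa a)-\phi(z,\xi_0)-\kappa\omega_0\cdot a-\tfrac12\kappa^2P_0a\cdot a\big].$$
The subtracted terms only contribute unimodular factors in $z$ or in $a$. All bounds are uniform in $(\xi_0,\omega_0)$. Finally, the original domain is covered by $O(\kappa^{-C})$ such pieces, and the Jacobians cost another factor $\kappa^{-C}$.
\end{proof}

From now on a \emph{ray} is a label $\ell=(a,b)$ with $|a|,|b|\le5$.

\section{Second step: a quaternionic structure}\label{sec:quat}
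Let $\zeta(\theta;v)\in\C^n$ be smooth for $|\theta|=1$ and $v$ in an open subset of $\R^{3n}$, with $\zeta(-\theta;v)=\overline{\zeta(\theta;v)}$. We call $\zeta$ \emph{admissible} if there are smooth $\Lambda(v)\in GL(\R^{3n})$ and $\Phi(\theta;v)\in GL_n(\C)$ such that
\begin{equation}\label{eq:adm}
d_v\zeta(\theta)\,\Lambda\dot v=\Phi(\theta)\,\zeta_0(\theta;\dot v)\qquad\text{for all }\dot v\in\R^{3n}.
\end{equation}

We attach an operator to an admissible map. For $c\in\C^{2n}$ define complex vector fields $Z'(c),Z(c)$ by applying $\Lambda$ to the two entries of $\sum_j\cD_jc_j$. By \eqref{eq:adm}, the map
$$c\mapsto Z_\theta(c)=Z(c)+\theta Z'(c)$$
is an isomorphism onto the complex kernel of $d_v\zeta(\theta)$. This kernel is involutive, so
$$[Z_\theta(c),Z_\theta(c')]=Z_\theta([c,c']_\theta)$$
for some bracket $[c,c']_\theta$.

This bracket is affine in $\theta$. Indeed, write the left side as $\Lambda(2\alpha\cdot\partial_Y+\beta\cdot\partial_z+2\gamma\cdot\partial_{\bar Y})$, with $\alpha,\beta,\gamma$ quadratic in $\theta$. Membership in the kernel means $\gamma=\theta(\theta\alpha+\beta)$. Hence $\alpha$ and $\gamma/\theta$ are affine, and they are the components of the bracket.

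The exterior derivative along the kernel thus acts on functions with values in $\bigwedge(\C^{2n})^*$ and has the form $d_0+\theta d_1$. Its square vanishes for every $\theta$, so
$$d_0^2=d_1^2=d_0d_1+d_1d_0=0.$$
We put $D=d_0d_1$.

Let $J$ act on each $\C^2$ by $J(c',c'')=(-\bar c'',\bar c')$. For a $k$-form set
$$\alpha^\sharp(c^1,\dots,c^k)=(-1)^k\overline{\alpha(Jc^1,\dots,Jc^k)}.$$
The identity $\overline{Z_\theta(c)}=-\bar\theta Z_{-\theta}(Jc)$ gives $(d_0\alpha)^\sharp=d_1\alpha^\sharp$ and $(d_1\alpha)^\sharp=-d_0\alpha^\sharp$. So $(DA)^\sharp=DA$ for real $A$, and
$$\cL_cA:=DA(c,Jc)$$
is a real operator with no term of order zero. Its principal part is $Z(c)\overline{Z(c)}+Z'(c)\overline{Z'(c)}$, a sum of four squares of real fields. If $\zeta=\zeta_0$ and $\Lambda=I$, then $\cL_c=\cL_c^0$, and we write $D^0$ for $D$.

We recall some linear algebra; see \cite{AV}. Two-forms with $\omega^\sharp=\omega$ correspond to quaternionic Hermitian matrices through $c\mapsto\omega(c,Jc)$, and so have $n$ real eigenvalues. Let $\beta_0$ correspond to $|c|^2$. We identify forms of top degree with numbers by dividing by $\beta_0^n$. A form $\omega\ge0$ is a sum of terms $\alpha\wedge\alpha^\sharp$, and a product of $n$ nonnegative forms is nonnegative. Consequently, if $\Theta$ is a product of $n-1$ nonnegative forms, then Cauchy--Schwarz gives
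\begin{equation}\label{eq:CS}
|\alpha\wedge\alpha'\wedge\Theta|^2\lesssim(\alpha\wedge\alpha^\sharp\wedge\Theta)\,|\alpha'|^2(\beta_0\wedge\Theta),\qquad|\omega\wedge\Theta|\lesssim|\omega|\,\beta_0\wedge\Theta
\end{equation}
for all one-forms $\alpha,\alpha'$ and all two-forms $\omega$.

The condition $DA\le0$ does not depend on the coordinates $v$. It is unchanged if we compose $\zeta$ with a local biholomorphism commuting with conjugation. It is also unchanged if we replace $(\Lambda,\Phi)$ by $(\Lambda E,\Phi E)$ with $E(v)\in GL_n(\R)$, since this changes the frame of the kernel by a matrix which commutes with $J$ and is independent of $\theta$.

\begin{lemma}\label{le:stab}
If $\zeta$ is admissible and $\delta=\|\zeta-\zeta_0\|_{C^4}$ is small, then after such a replacement the coefficients of $\cL_c-\cL_c^0$ are $O(\delta|c|^2)$ in $C^2$.
\end{lemma}

\begin{proof}
For an arbitrary real matrix $\Lambda$ define $\Phi_\Lambda(\theta)\dot z=d_v\zeta(\theta)\Lambda(\dot z,0)$. Consider the linear map
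$$\mathcal N\Lambda=\big(d_v\zeta\,\Lambda-\Phi_\Lambda\zeta_0,\ \text{the mean of }\Phi_\Lambda\text{ over }\theta\big),$$
with the first entry measured in $L^2$ of the circle. For $\zeta=\zeta_0$ it is injective. Indeed, if the first entry vanishes, then $\theta^{\pm1}\Phi_\Lambda$ have only the Fourier modes $0,\pm1$, so $\Phi_\Lambda$ is constant. Hence $\mathcal N$ is uniformly injective for small $\delta$.

The matrix in \eqref{eq:adm} has $\mathcal N\Lambda=(0,E_0)$ with $E_0$ real, and $\mathcal N(\Lambda E)=(0,E_0E)$. So $E_0$ is invertible, and we may arrange $E_0=I$. Then $\Lambda=(\mathcal N^*\mathcal N)^{-1}\mathcal N^*(0,I)=I+O(\delta)$ in $C^3$.
\end{proof}

Put $\cW=\{|z|<200,\ 0<|\tau|<200,\ |y|<200|\tau|\}$.

\begin{proposition}\label{prop:zeta}
There is an admissible map $\zeta=(T,X)$ on $\cW$ with
\begin{equation}\label{eq:close}
|\nabla^k(\zeta-\zeta_0)|\lesssim\kappa|\tau|^{1-k},\qquad|\nabla^k(\Lambda-I)|\lesssim\kappa|\tau|^{-k}\qquad(k\ge0).
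\end{equation}
For each ray $\ell$ there is a map $\pi_\ell(v_0)=(a+bt,b\tau)+O(\kappa)$ on $|v_0|<15$, the bound holding with all derivatives, such that
\begin{equation}\label{eq:onray}
X-\gamma_\ell(T)=O(\kappa^N)\quad\text{when }v'=\pi_\ell(v_0),\ \tau\ne0.
\end{equation}
The $y$-component of $\pi_\ell$ vanishes at $\tau=0$.
\end{proposition}

\begin{proof}
Call a Laurent series in $\theta$ \emph{symmetric} if its value at $-1/\bar\theta$ is the conjugate of its value at $\theta$. Call its terms of degree $0,\pm1$ its \emph{central part}. Put $\sigma=\tau\theta$. We look for a symmetric series
$$\zeta=\zeta_0(\theta;v)+p(\sigma)+\bar p(-|\tau|^2/\sigma),\qquad p(\sigma)=\sum_{k\ge2}p_k\sigma^k,$$
where $\bar p$ has the conjugate coefficients. We require that, on $|\sigma|=10^4$, the function $\zeta+g(\zeta)$ has no powers of $\sigma$ above the first. Equivalently,
\begin{equation}\label{eq:fix}
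p=-\Pi_{\ge2}\,g(\zeta),
\end{equation}
where $\Pi_{\ge2}$ keeps the powers of degree at least two.

We work in the Wiener algebra of that circle, with $\|p\|\le1$. As a function of $\sigma$, the series $\zeta$ depends smoothly on $p$ and on the bounded parameters $z$, $y/\tau$, $|\tau|^2$. Its first component is dominated by the term $\sigma/2$, so it is invertible. The right side of \eqref{eq:fix} is therefore $O(\kappa)$ with all derivatives. The contraction principle gives a solution $p$ which is $O(\kappa)$ with all derivatives in these parameters. This proves the first bound in \eqref{eq:close}.

By Cauchy's theorem the requirement also holds on all circles near $|\sigma|=5000$. Differentiate it in $v$. We find that $\dot\zeta=d_v\zeta\,\dot v$ is a symmetric series such that
\begin{equation}\label{eq:lin}
(I+g'(\zeta))\dot\zeta\ \text{ has no powers above the first on }|\sigma|=5000 .
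\end{equation}
Its central part is $\zeta_0(\theta;\dot v)$. Since $g'=O(\kappa)$, a symmetric solution of \eqref{eq:lin} is determined by its central part.

Another contraction gives a symmetric matrix series $\Phi=I+O(\kappa)$, with constant term $I$, such that $(I+g'(\zeta))\Phi$ has no positive powers on this circle. Then $\Phi\zeta_0(\cdot;\dot v)$ solves \eqref{eq:lin}. Define $\Lambda\dot v$ by requiring its central part to be $\zeta_0(\cdot;\Lambda\dot v)$. This gives \eqref{eq:adm} and the second bound in \eqref{eq:close}.

Finally, for $u\in\R^3$ with $|u|<16$, consider the symmetric Laurent polynomial $\widetilde\zeta=\Gamma_\ell(\zeta_0(\theta;u))$. Its central part is $\zeta_0(\theta;v(u))$ for a polynomial map $v(u)$. If $u=(t_1,\tau_1)$, then $Y(u)=\tau_1((1,b)+O(\kappa))$, and the coefficient of $\theta^k$ is $O(\kappa|\tau_1|^k)$ for $k\ge2$. The image of $v(u)$ contains the graph of a map $\pi_\ell$ of the stated form.

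The function $\Gamma_\ell^\infty(\zeta_0(\theta;u))$ is holomorphic for $|\sigma|\ge5000$, with at most a simple pole at infinity. So by \eqref{eq:glue}, $\widetilde\zeta$ solves \eqref{eq:fix} up to $O(\kappa^N)$. Hence $\zeta(\theta;v(u))=\widetilde\zeta+O(\kappa^N)$, which gives \eqref{eq:onray}.
\end{proof}

In what follows $D$ is the operator of this map $\zeta$. The next lemma says that it stays close to $D^0$ when a tube about a ray is rescaled, even if the tube is very thin.

\begin{lemma}\label{le:tube}
Let $0\le t_0\le2$, $\lambda^{-1}\le h\le\kappa r$, $10\le M\le R^3$ and $Mr\le10$. Define
\begin{equation}\label{eq:hat}
v_0=(t_0,0)+r\hat v_0,\qquad v'=\pi_\ell(v_0)+h\hat v',\qquad\hat\zeta=\Big(\frac{T-t_0}r,\frac{X-\gamma_\ell(T)}h\Big).
\end{equation}
On $\{|\hat v|<M,\ |\hat\tau|>\frac14\}$ we have $\hat\zeta=\zeta_0(\theta;\hat v)+O(\kappa M^C)$ in $C^4$. There the condition $DA\le0$ is equivalent to inequalities $\hat\cL_cA\le0$, $|c|=1$, where the coefficients of $\hat\cL_c-\cL^0_c$ are $O(\kappa M^C)$ in $C^2$.
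\end{lemma}

\begin{proof}
The claim for the first component follows from \eqref{eq:close}. Put $X_\ell=X-\gamma_\ell(T)$. The second component is
$$h^{-1}X_\ell(v_0,\pi_\ell)+\int_0^1\partial_{v'}X_\ell(v_0,\pi_\ell+uh\hat v')\,\hat v'\,du .$$
Interpolate \eqref{eq:onray} with the bound $O(\lambda^C)$ for fifth derivatives. For large $N$ this shows that the first term is $O(\lambda^{-1})$ in $C^4$. By \eqref{eq:close}, $\partial_{v'}X_\ell$ differs from $\zeta_0(\theta;\cdot)$ by a term whose $k$-th derivatives are $O(\kappa|\tau|^{-k})$. Since $h\le r\le4|\tau|$, the claim for $\hat\zeta$ follows. The map $\hat\zeta$ is admissible, so Lemma \ref{le:stab} applies.
\end{proof}

\section{Third step: construction of a weight}\label{sec:weight}
Put $\varsigma=1/\log\lambda$ and
$$\psi=|z|^2+|\tau|^2+|y/\tau|^2+(\varsigma\log|\tau|)^2-10^4,\qquad\Omega=\{\psi<0\}.$$
The set $\{\psi\le1\}$ is compact in $\cW$, and $\Omega$ contains all the regions in Lemma \ref{le:tube}. Fix $w\ge0$ supported in $U$ with $\|w\|_n=1$. Put
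$$r_0=\hbar\kappa^{-2},\qquad\bar w(z)=r_0^{-n}\int_{|z'-z|\le r_0}w(z')\,dz' .$$

\begin{proposition}\label{prop:weight}
There is $A\in C^{1,1}_{\rm loc}(\Omega)$ such that:

\textup{(a)} $1\le A\le\lambda^C$ and $DA\le0$;

\textup{(b)} $A(v)\gtrsim\bar w(z')$ if $r_0\le|\tau|\le2r_0$, $|y|\le20r_0$ and $|z-z'|\le10r_0$;

\textup{(c)} $\displaystyle\int_\Omega A^n\,|v_0|^{-1}|\tau|^{-2n}\,dv\lesssim(\log\lambda)^C$.
\end{proposition}

\begin{proof}
\emph{Two auxiliary functions.} Put $\beta=|\tau|^{-2}\beta_0$. On $\Omega$ let
$$G=|v_0|^{\varsigma-1}(1-\psi)^\varsigma\sim|v_0|^{-1}.$$
The Levi form in $Y$ of $|y/\tau|^2+(\varsigma\log|\tau|)^2$ is $|d(y/\tau)|^2+\frac12\varsigma^2|d\tau/\tau|^2$. Hence $D^0\psi\gtrsim\varsigma^2\beta$. Also $D^0|v_0|^{-1}=0$, so concavity of the geometric mean gives $-D^0G\gtrsim\varsigma^3G\beta$. We have $|\nabla^k\psi|+G^{-1}|\nabla^kG|\lesssim|\tau|^{-k}$ for $k=1,2$. By \eqref{eq:close} we conclude that
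\begin{equation}\label{eq:strict}
\varsigma^2\beta\lesssim D\psi\lesssim\beta\ \text{ on }\{\psi\le1\},\qquad-DG\gtrsim\varsigma^3G\beta\ \text{ on }\Omega .
\end{equation}

\emph{Construction of $A$.} Let $w^*(v)=r_0^{-2-n}\chi_1(|\tau|/r_0)\int w(z')\chi_2((z-z')/r_0)\,dz'$. Here $\chi_1\in C_c^\infty(0,\infty)$ and $\chi_2\in C_c^\infty(\R^n)$ are nonnegative, and equal one on $[\frac12,3]$ and on the ball of radius $20$ respectively. Then $w^*\le\lambda^C$ and
\begin{equation}\label{eq:source}
\int_\Omega(w^*)^nG\,dv\lesssim1.
\end{equation}
Let $\cL A$ be the sum of the eigenvalues of $DA$. Let $(\cL^\alpha,w^\alpha)$ run through the pairs $(\cL_c,0)$ with $|c|=1$, and the one further pair $(\cL,w^*)$. Extend the operators to $\R^{3n}$ by multiplying them by the square of a cutoff in $C_c^\infty(\cW)$ equal to one on $\{\psi\le1\}$.

Choose $1\le M\le\lambda^C$ with $M\cL^\alpha\psi\ge1+\sup w^*$ on $\{\psi\le1\}$. Choose a smooth $\Upsilon\ge\frac14$ equal to $1-M\psi$ on $\{\psi\le1/(2M)\}$. Then choose a smooth $k\ge0$ which vanishes on $\Omega$ and is so large off $\{\psi\le1/(2M)\}$ that
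\begin{equation}\label{eq:barrier}
\cL^\alpha\Upsilon-k\Upsilon+w^*\le-1\quad\text{on }\R^{3n},\text{ for all }\alpha .
\end{equation}
We take both functions constant outside a compact set. Let
$$V(s,v)=\sup\mathbf E\int_0^sw^{\alpha_u}(\mathsf v_u)\,e^{-\int_0^uk(\mathsf v_{u'})du'}\,du$$
be the value function of the controlled diffusion $\mathsf v_u$ with generators $\cL^\alpha$, started at $v$.

We use the following theorem of Krylov \cite[\S4.7]{Kry}. Suppose that the diffusion vector fields, drifts, discount and payoff are smooth with uniformly bounded derivatives, and continuous in the control. On an open set where one generator is elliptic, $\partial_sV$ and $\nabla^2_vV$ are then locally bounded, and
$$\partial_sV=\sup_\alpha(\cL^\alpha V-kV+w^\alpha)\quad\text{almost everywhere}.$$

By It\^o's formula and \eqref{eq:barrier}, $0\le V\le\Upsilon$, and $\mathbf Ee^{-\int_0^sk}$ decays exponentially in $s$, uniformly over controls and starting points. So $0\le\partial_sV\to0$ uniformly as $s\to\infty$. Given $0<\delta<1$, take a sufficiently large generic $s$ and put
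$$A=1+V(s,\cdot)-\delta\psi,\qquad\omega=-DA .$$
On $\Omega$ we have $1\le A\le2+(M+1)|\psi|$, $\omega\ge0$ and $\cL A\le-w^*$. This proves (a). Comparison with a quadratic function on the ball of radius $r_0/2$ about $v$ proves (b).

The supremum in the Bellman equation is nonnegative. Hence at almost every point of $\Omega$, either the least eigenvalue of $\omega$ is at most $C_\lambda\delta$, or its trace is at most $w^*+C_\lambda\delta$. Here $C_\lambda$ is independent of $\delta$. Therefore
\begin{equation}\label{eq:MA}
\omega^n\lesssim(w^*)^n+C_\lambda\delta\,(1+\omega^{n-1}\wedge\beta_0).
\end{equation}

\emph{Integration by parts.} For compactly supported forms $\alpha$ of degree $2n-1$ we have $\int d_i\alpha=\int\varpi_i\wedge\alpha$. The one-forms $\varpi_0,\varpi_1$ are made from the divergences and brackets of the frame, so $|\nabla^j\varpi_i|\lesssim\kappa|\tau|^{-1-j}$. Let $\Theta$ be a product of $n-1$ factors, each equal to $\omega$ or $D\psi$. It is annihilated by $d_0$ and $d_1$. For $F$ with compact support in $\Omega$, two integrations by parts give
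\begin{multline}\label{eq:parts}
\int F\,DF'\wedge\Theta=\int F'\big[DF+d_1F\wedge\varpi_0+\varpi_1\wedge d_0F\\+F(d_1\varpi_0-\varpi_1\wedge\varpi_0)\big]\wedge\Theta .
\end{multline}
This is proved for smooth functions. It extends to $C^{1,1}$ functions by mollification, since only second derivatives occur in it.

First take $F$ to be a cutoff and $F'=A$. By \eqref{eq:CS}, \eqref{eq:strict} and induction on $j$, the integral of $\omega^j\wedge(D\psi)^{n-j}$ over any compact subset of $\Omega$ is bounded independently of $\delta$. The function $H=(A-3)_+$ is supported in a compact subset of $\Omega$ independent of $\delta$, and $H^\varsigma\lesssim1$. Put
$$\mathcal E_j=\int GH^{j+\varsigma}\,\omega^{n-j}\wedge(D\psi)^j,\qquad0\le j\le n .$$
By \eqref{eq:source} and \eqref{eq:MA}, we can fix $\delta$ so small that $\mathcal E_0\lesssim1$.

Now let $j\ge1$ and $e=j+\varsigma$. Take $F=H^e$, $F'=G$ and $\Theta=\omega^{n-j}\wedge(D\psi)^{j-1}$. We have
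$$DF=-eH^{e-1}\omega+e(e-1)H^{e-2}d_0H\wedge d_1H .$$
By \eqref{eq:CS}, the last term absorbs the two first order terms in \eqref{eq:parts}. This leaves
$$\int H^e(-DG)\wedge\Theta\le e\int GH^{e-1}\omega\wedge\Theta+O(\kappa/\varsigma)\int GH^e\beta\wedge\Theta .$$
(For $j=1$, first mollify the function $\chi(u)=u_+^e$. The inequality $\chi'^2\le\frac e{e-1}\chi\chi''$, which is all we use, survives mollification.) By \eqref{eq:strict} the last term can be moved to the left, and $\mathcal E_j\lesssim\varsigma^{-3}\mathcal E_{j-1}$. Thus $\mathcal E_n\lesssim\varsigma^{-3n}$. Since $A^n\lesssim1+H^{n+\varsigma}$ and $\int_\Omega G|\tau|^{-2n}dv\lesssim\varsigma^{-2}$, we obtain (c).
\end{proof}

For $\lambda^{-1}\le h\le\kappa r$ and $r\le1$, let $A[\ell,t_0,r,h]$ be the infimum of $A$ over the \emph{box}
$$\Big\{v\in\cW:\ |t-t_0|\le r,\ \ r\le|\tau|\le2r,\ \ \max_{|\theta|=1}|X-\gamma_\ell(T)|\le h\Big\}.$$
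By Proposition \ref{prop:zeta}, the maximum is comparable to $|v'-\pi_\ell(v_0)|$, up to $O(\kappa^N)$. So the box has measure $\sim r^3h^{3m}$. By Lemma \ref{le:tube} and Harnack's inequality, $A[\ell,t_0,r,h]$ changes by a factor depending only on $n$ if $r$ is doubled or $t_0$ is moved by $r$.

A \emph{flat box} is defined in the same way, with $\zeta_0$ in place of $\zeta$ and a real affine function $\gamma$ in place of $\gamma_\ell$. The infimum of a function $\tA$ over it is written $\tA[\gamma,t_0,r,h]$.

\begin{lemma}\label{le:flatten}
Let $r\le\kappa$ and use the coordinates \eqref{eq:hat}. On $\mathcal R=\{|\hat v|<R^2,\ |\hat\tau|>\frac12\}$ there is a smooth $\tA>0$, with $D^0\tA\le0$ and $\|\tA\|_{C^2}\le\lambda^C$, which has the following property. Let $\gamma$ be real affine, with $\gamma(0)=O(R)$ and slope $O(1)$. Let $\ell'$ be a ray such that
$$h^{-1}(\gamma_{\ell'}-\gamma_\ell)(t_0+r\hat T)=\gamma(\hat T)+o(1)\quad\text{for complex }|\hat T|\le10R .$$
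Then, for $|t_1|\le2R$ and $1\le h'\le r'\le R$,
$$A[\ell',t_0+rt_1,rr',hh']\sim\tA[\gamma,t_1,r',h'].$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{le:tube} with $M=R^3$, and put $A_*=A[\ell,t_0,r,h]$. Any two points near $\mathcal R$ are joined by a chain of $O(\log R)$ balls with radii a small multiple of $|\hat\tau|$. By Harnack's inequality, near $\mathcal R$ we therefore have $A\ge R^{-C}A_*$, and the averages of $A$ over balls of radius $1/100$ are at most $R^CA_*$.

Let $\chi$ be a mollifier supported in such a ball. Moving derivatives onto $\chi$ and the coefficients gives $\cL_c^0(A*\chi)\le\kappa R^CA_*|c|^2$. So
$$\tA=A*\chi+\kappa R^CA_*(R^4-|\hat v|^2)$$
satisfies $D^0\tA\le0$, and the added term is smaller than $\inf_{\mathcal R}A$.

The curved box in the statement lies between the flat boxes of widths $h'/2$ and $2h'$. A real affine map of distortion at most $R^C$ takes these to unit size, and it preserves the family of operators $\cL_c^0$. Harnack's inequality shows that the infima and averages of $A$ over these boxes, and over their slight enlargements, are all comparable. The claim follows.
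\end{proof}

The next lemma uses the fact that the position of a ray at $t=0$ is its frequency $a$.

\begin{lemma}\label{le:top}
Let $\lambda^{-1}\le h\le\kappa^3$. There is $F$ on $\R^m$ with $\|F\|_n\lesssim\kappa^{-C}$ such that $A[\ell,t_0,r,h]\le F(a')$ whenever $\ell=(a,b)$, $0\le t_0\le2$, $\kappa^2\le r\le\kappa$ and $|a'-a|\le h\kappa^{-2}$.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:down}
A[\ell,0,Rr,h]\lesssim(\log R)\,A[\ell,0,r,h]\qquad(h/\kappa\le r\le\kappa).
\end{equation}
For fixed $\hat v'$, the function $\tA$ of Lemma \ref{le:flatten} is superharmonic in $\hat v_0$. Let $k$ solve \eqref{eq:ode} with $c=\pi/(2R)$, $k(\frac34)=0$ and $k(R)=1$. Compare $\tA$ with the harmonic function
$$\tA[0,0,R,1]\cos(c\hat t)\,k(|\hat\tau|)\quad\text{on }|\hat t|\le R,\ \tfrac34\le|\hat\tau|\le R .$$
This gives $\tA[0,0,1,1]\gtrsim\tA[0,0,R,1]/\log R$, which proves \eqref{eq:down}.

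Put $r_*=h/\kappa$. At a cost $\kappa^{-C}$ we may increase $r$ to $1$, move $t_0$ to $0$, and decrease $r$ to the largest number $R^jr_*\le\kappa$. Then $O(\eps^{-2})$ applications of \eqref{eq:down} give
$$A[\ell,t_0,r,h]\lesssim\kappa^{-C}A[\ell,0,r_*,h].$$
Since $\gamma_\ell(0)=a$, the last box lies in
$$E(a')=\{v\in\Omega:\ |t|\le r_*,\ r_*\le|\tau|\le2r_*,\ |x-a'|\le2r_*/\kappa\}.$$
So we may take $F(a')^n=\kappa^{-C}r_*^{-3n}\int_{E(a')}A^n$. Because $3n-m=2n+1$, Fubini's theorem and Proposition \ref{prop:weight}(c) give $\|F\|_n\lesssim\kappa^{-C}$.
\end{proof}

\section{Fourth step: a weighted estimate for the paraboloid}\label{sec:flat}
This section concerns the flat structure, and we drop the hats. For $k\in C_c^\infty(\R^m)$ and $s=|\tau|>0$ put
\begin{align*}
u(t,x)&=\int e^{i(x\cdot\xi-t|\xi|^2/2)}k(\xi)\,d\xi,\\
\Psi(v)&=s^{-m/2}\int e^{i(x\cdot\xi-t|\xi|^2/2)}e^{-|y-\tau\xi|^2/(2s)}k(\xi)\,d\xi,\qquad\varrho=|\Psi|^2 .
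\end{align*}

\begin{lemma}\label{le:current}
There is a positive semidefinite block matrix $(\mathcal J_{ji})_{0\le i,j\le m}$ such that, for every smooth $B$ with compact support in $v'$,
$$\Delta_{v_0}\int B\varrho\,dv'=\frac12\int\sum_{i,j}\tr\big((\cD_i\cD_jB)\mathcal J_{ji}\big)\,dv' .$$
Its entries are combinations of derivatives of $\varrho$ of order at most two, with coefficients polynomially bounded in $|y|$ and $1/s$.
\end{lemma}

\begin{proof}
At the given point $v_0$, use in each copy of $\R^3$ the basis $e_1,e_2,e_3$ formed by the real axis, $\tau/s$ and $i\tau/s$. Then $\cD_j=\sum_l\sigma_l\partial_{jl}$, with anticommuting Hermitian involutions $\sigma_l$. Let $\eta_j$ be the second coordinate of $v_j$. In this proof $i,j\ge1$ unless stated otherwise. We have
$$\varrho=s^{-m}e^{-|y|^2/s}|u(t-is,x-i\eta)|^2 .$$
Off its zeros, the logarithm of the last factor is pluriharmonic in $x-i\eta$, so it is annihilated by $\cD_j\cD_i$. Therefore
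\begin{equation}\label{eq:log}
\cD_j\cD_i\log\varrho=-\frac4s\delta_{ij}.
\end{equation}

Let $\mathcal V(x,\xi)$ be the Wigner distribution of $u(0,\cdot)$, suitably normalized, and let $\Delta'$ be the Laplacian in $v'$. The standard formula for a Gaussian windowed Fourier transform gives
$$\int B\varrho\,dv'=\iint\mathcal V(x,\xi)\,(e^{s\Delta'/4}B)(t,\tau,x+t\xi,\tau\xi)\,dx\,d\xi .$$
In $\R^3$ we have $\nabla s=e_2$ and $\Delta s=1/s$. So applying $\Delta_{v_0}$ replaces $B$ on the right by
$$\Big[\Big(\nabla_0+\sum_j\xi_j\nabla_j+\tfrac14e_2\Delta'\Big)^2+\frac1{4s}\Delta'\Big]B .$$
When moved inside the heat operator, $\xi_j$ becomes $\eta_j/s-\frac12\partial_{j2}$. Write products of such operators with all derivatives to the right of all coefficients. The reordering adds $-\delta_{ij}/(2s)$ to $\xi_i\xi_j$. Put
$$C_0=I,\qquad C_j=\frac{\eta_j}s-\frac14\sigma_2\cD_j,\qquad C_j^*=\frac{\eta_j}s-\frac14\cD_j\sigma_2 .$$
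Since $\cD_j\sigma_2\cD_j=2\partial_{j2}\cD_j-\sigma_2\cD_j^2$, we obtain, with this ordering,
$$\Delta_{v_0}\int B\varrho=\int\varrho\,\Big[\frac12\sum_{i,j\ge0}\tr(\cD_i\cD_jC_jC_i^*)-\frac1{4s}\Delta'\Big]B .$$

Integrate by parts the derivatives in $C_jC_i^*$. Put $c_0=I$ and $c_j=\eta_j/s+\frac14\sigma_2\cD_j\log\varrho$. If an index is zero, $\varrho C_jC_i^*$ is replaced by $\varrho c_jc_i^*$. Otherwise it is replaced by
\begin{multline*}
\frac{\eta_i\eta_j}{s^2}\varrho+\frac1{4s}\sigma_2\cD_j(\eta_i\varrho)+\frac1{4s}\cD_i(\eta_j\varrho)\sigma_2+\frac1{16}\sigma_2(\cD_j\cD_i\varrho)\sigma_2\\
=\varrho\Big[c_jc_i^*+\frac{\delta_{ij}}{2s}+\frac1{16}\sigma_2(\cD_j\cD_i\log\varrho)\sigma_2\Big]
=\varrho\Big[c_jc_i^*+\frac{\delta_{ij}}{4s}\Big],
\end{multline*}
by \eqref{eq:log}. The last term cancels $-\Delta'/(4s)$. Thus $\mathcal J_{ji}=\varrho c_jc_i^*$ where $\varrho>0$, and positivity extends by continuity.
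\end{proof}

\begin{proposition}\label{prop:flat}
Let $\tA>0$ be smooth on $\mathcal R$, with $D^0\tA\le0$ and $\|\tA\|_{C^2}\le\lambda^C$. Let $\{Q\}$ be disjoint cubes of side $\sim R^{-1/2}$ in a fixed ball, with centers $\xi_Q$. Suppose that
$$u_Q(z)=\int_Qe^{i(x\cdot\xi-t|\xi|^2/2)}\mathfrak b(z,\xi)\,d\xi,\qquad\int\sup_{|z|\le2R}|\nabla_z^j\mathfrak b|\,d\xi\lesssim\lambda^CR^{-j}\quad(j\ge0).$$
Let $\gamma_{z,\xi}$ be the line through $z$ with slope $\xi$. Put
$$\tA_1(z)=\tA[\gamma_{z,0},t,1,1],\qquad\tA_Q(z)=\tA[\gamma_{z,\xi_Q},t,R,R^{1/2}].$$
Then, up to a negligible error,
$$\int_{|z|\le R}\Big|\sum_Qu_Q\Big|^2\tA_1\lesssim R^{3\eps}\sum_Q\int_{|z|\le2R}|u_Q|^2\tA_Q .$$
\end{proposition}

\begin{proof}
We omit negligible errors. Let $\chi$ be a bump function equal to one on $|z|\le R$ and supported in $|z|\le2R$. The Fourier transform of $\chi u_Q$ is negligible outside the $R^{\eps-1}$-neighborhood of the part of the paraboloid over $Q$. Multiplying it by a cutoff to this neighborhood gives
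$$\Big|\chi\sum_Qu_Q\Big|^2\lesssim R^{2\eps-1}\int_{-2R}^{2R}|u^{t'}|^2\,dt' .$$
Here $u^{t'}$ is the free Schr\"odinger solution whose value at time $t'$ is $\sum_QP_Qg_Q$, where $g_Q=(\chi u_Q)(t',\cdot)$ and $P_Q$ is a smooth frequency cutoff to $2Q$. So it suffices to prove, for $u=u^{t'}$, that
\begin{equation}\label{eq:free}
\int_{|z|\le R}|u|^2\tA_1\lesssim R\log R\sum_Q\int|g_Q(x')|^2\tA_Q(t',x')\,dx' .
\end{equation}

For $|v_0|\le10R$ and $s\ge\frac12$, the density $\varrho$ of $u$ and its derivatives are negligible on $|v'|\ge R^{3/2}$. Cut $\tA$ off smoothly there, and put $\mathcal I(v_0)=\int\tA\varrho\,dv'$. By Lemma \ref{le:current}, $\mathcal I$ is superharmonic once we add a negligible multiple of $R^4-|v_0|^2$. Let $c=\pi/(4R)$ and
$$\bar{\mathcal I}(s)=\int_{-2R}^{2R}\int_0^{2\pi}\mathcal I(t,se^{i\vartheta})\cos(ct)\,d\vartheta\,dt .$$
Since $\mathcal I\ge0$, integration by parts in $t$ gives $\bar{\mathcal I}''+\bar{\mathcal I}'/s\le c^2\bar{\mathcal I}$. Comparison with the solution of \eqref{eq:ode} vanishing at $4R$ yields
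\begin{equation}\label{eq:compare}
\bar{\mathcal I}(1)\lesssim(\log R)\,\bar{\mathcal I}(s)\qquad(R\le s\le2R).
\end{equation}

Suppose that $|\tau|=1$ and $|y|\le1$. As $u$ has bounded frequencies, $u(t,\cdot)$ is the convolution of $\Psi(t,\tau,\cdot,y)$ with a uniformly Schwartz kernel. Harnack chains give $\tA_1(z)\lesssim(1+|z-z'|)^C\tA_1(z')$, and $\tA_1(z)\le\tA(z,\tau,y)$ by definition. So the left side of \eqref{eq:free} is $O(\bar{\mathcal I}(1))$.

For $R\le s\le2R$ and $|t|\le2R$, put
$$d_Q=R^{-1/2}\big(|x-x'-(t-t')\xi_Q|+|y-\tau\xi_Q|\big).$$
Integration by parts in $\xi$ bounds the kernel taking $g_Q(x')$ to $\Psi(v)$ by $O(R^{-m}(1+d_Q)^{-j})$, for every $j$. Cauchy--Schwarz in $Q$ and $x'$ then gives
$$\varrho(v)\lesssim R^{-3m/2}\sum_Q\int|g_Q(x')|^2(1+d_Q)^{-j}\,dx' .$$
For $1\le M\le R^{1/2}$, Harnack's inequality shows that the average of $\tA$ over $\{|t|\le2R,\ R\le s\le2R,\ d_Q\le M\}$ is $O(\tA_Q(t',x'))$. Larger values of $d_Q$ contribute negligibly. Summing over dyadic $M$, we get
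$$\frac1R\int_R^{2R}\bar{\mathcal I}(s)\,ds\lesssim R\sum_Q\int|g_Q(x')|^2\tA_Q(t',x')\,dx' .$$
Together with \eqref{eq:compare}, this proves \eqref{eq:free}.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}
\begin{proof}[Proof of \eqref{eq:crit}]
Let $f$ be supported in $|a|\le1$ with $\|f\|_{q_n}=1$. The exponent dual to $q_n/2$ is $n$. By Lemma \ref{le:normal} it therefore suffices to show that
\begin{equation}\label{eq:goal}
\int|\cT f|^2w\lesssim\lambda^{-m+C\eps}
\end{equation}
for $w$ as in Section \ref{sec:weight}. Let $A$ be its majorant. We again omit negligible errors. Put
$$r_j=R^jr_0,\qquad h_j=(\hbar r_j)^{1/2},\qquad\delta_j=h_j/r_j=\kappa R^{-j/2}\qquad(0\le j\le j_*),$$
where $j_*\le2\eps^{-2}$ is the last index with $r_j\le\kappa$. Take nested grids $\mathcal Q_j$ of cubes $Q$ of side $\delta_j$, with centers $a_Q$, and write $f_Q=f1_Q$. Let $\ell(z,a)=(a,b(z,a))$, and let $U_j$ be the $(j+1)\kappa^{1/2}$-neighborhood of $U$. Define
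$$E_j=\sum_{Q\in\mathcal Q_j}\int_{U_j}|\cT f_Q(z)|^2\,A[\ell(z,a_Q),t,r_j,h_j]\,dz .$$

\emph{The first scale.} After a smooth cutoff in $z$, the Fourier transform of $\cT f$ is negligible outside a ball of radius $O(1/\hbar)$. Hence $\int|\cT f|^2w\lesssim\kappa^{-2n}\int|\cT f|^2\bar w$. Cauchy--Schwarz over $\mathcal Q_0$ and Proposition \ref{prop:weight}(b) give
\begin{equation}\label{eq:first}
\int|\cT f|^2w\lesssim\kappa^{-C}E_0 .
\end{equation}

\emph{One step.} We claim that
\begin{equation}\label{eq:step}
E_j\lesssim R^{3\eps}E_{j+1}\qquad(j<j_*).
\end{equation}
Fix $Q\in\mathcal Q_j$, and drop the index from $r_j,h_j,\delta_j$. For $z_0=(t_0,x_0)\in U_j$ let $\ell=\ell(z_0,a_Q)=(a_Q,b_0)$, and substitute
$$t=t_0+r\hat t,\qquad x=\gamma_\ell(t)+h\hat x,\qquad a=a_Q-\delta t_0\xi .$$
Expand in $a-a_Q$, using Lemma \ref{le:normal}(i),(iii) and $h\delta=r\delta^2=\hbar$. For $|\hat z|\le2R$ and $a\in Q$ we find
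$$\hbar^{-1}\big[\varphi(z,a)-\varphi(z,a_Q)-\varphi(z_0,a)+\varphi(z_0,a_Q)\big]=\hat x\cdot\xi-\tfrac12\hat t|\xi|^2+\mathfrak e(\hat z,\xi).$$
Here $\mathfrak e$ and its gradient in $\hat z$ are $O(\kappa R^C)$, and its derivatives of order $k\ge2$ are $O(Rr^{k-1})$. Indeed, the linear term of the expansion involves $b(z,a_Q)-b_0$. This is a smooth matrix $t^{-1}I+O(\kappa)$ applied to $h\hat x+O(\kappa^N)$. The remaining terms are $r^{-1}$ times the increment from $z_0$ to $z$ of a smooth function $t_0^2|\xi|^2/(2t)+O(\kappa)$.

So, up to a common unimodular factor, the functions $\cT f_{Q'}$, with $Q'\in\mathcal Q_{j+1}$ and $Q'\subset Q$, satisfy the hypotheses of Proposition \ref{prop:flat}.

Next let $\ell'=\ell(z,a)$, with $z,a$ as above. Then $b(z,a)-b_0=\delta(\xi+O(\kappa R^C))$. We also have $\partial_\ell\gamma_\ell(T)=(I,TI)+O(\kappa)$, with derivatives in $T$. It follows that $\ell'$ satisfies the hypothesis of Lemma \ref{le:flatten} with $\gamma=\gamma_{\hat z,\xi}$. That lemma and Proposition \ref{prop:flat} give
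\begin{multline*}
\int_{|\hat z|\le R}|\cT f_Q|^2A[\ell(z,a_Q),t,r,h]\,dz\\
\lesssim R^{3\eps}\sum_{Q'\subset Q}\int_{|\hat z|\le2R}|\cT f_{Q'}|^2A[\ell(z,a_{Q'}),t,Rr,R^{1/2}h]\,dz .
\end{multline*}
In the coordinates $(t,b(z,a_Q))$, the regions $|\hat z|\le R$ are comparable to translates of one rectangle. Hence we can cover $U_j$ by such regions, with doubles which have bounded overlap and lie in $U_{j+1}$. Summing over them and over $Q$ proves \eqref{eq:step}.

\emph{The last scale.} H\"ormander's $L^2$ theorem \cite{Hor} gives $\int_{U_{j_*}}|\cT f_Q|^2\lesssim\hbar^m\|f_Q\|_2^2$. Lemma \ref{le:top}, with $h=h_{j_*}$, now yields
$$E_{j_*}\lesssim\hbar^m\sum_Q\big(\inf_QF\big)\|f_Q\|_2^2\le\hbar^m\|F\|_n\|f\|_{q_n}^2\lesssim\lambda^{-m}\kappa^{-C}.$$
Since $R^{j_*}\le\lambda$, this bound together with \eqref{eq:first} and \eqref{eq:step} proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
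We use the $\eps$-removal lemma of \cite[\S12]{GHI}. It applies to a phase satisfying (H1) and (H2) for which
\begin{equation}\label{eq:local}
\|T_\lambda f\|_{L^q(B)}\lesssim_\eps\rho^\eps\lambda^{-n/q}\|f\|_q
\end{equation}
holds for all amplitudes, all $q\ge q_n$, all $\eps>0$ and all balls $B$ of radius $\rho/\lambda$, $1\le\rho\le\lambda$. Its conclusion is \eqref{eq:main} for $p=q>q_n$.

To verify \eqref{eq:local}, we may assume that $r=\rho/\lambda$ is small. Rescaling $B=B(z_0,r)$ to unit size gives an operator with parameter $\rho$ and phase
$$r^{-1}[\phi(z_0+rz,\xi)-\phi(z_0,\xi)].$$
These phases are definite, satisfy (B), and are uniformly smooth and nondegenerate. So \eqref{eq:crit} applies with a uniform constant and gives \eqref{eq:local} for $q=q_n$. Larger $q$ follow by interpolation with $L^\infty$.

We thus have \eqref{eq:main} for $p=q>q_n$. Interpolation with the trivial $L^1\to L^\infty$ bound, and H\"older's inequality, give the whole range in the theorem.

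In that range $q\ge2$ and $q'\le p$. As in \cite{Nic} and the second proof in \cite{Shao}, we apply the Hausdorff--Young inequality in $y$, and then Minkowski's inequality. The left side of \eqref{eq:cone} is at most a constant times
$$\lambda^{-1/q}\Big\|\,\|T_{\lambda\rho}[F(\rho,\cdot)]\|_{L^q_z}\Big\|_{L^{q'}_\rho[1,2]}\lesssim\lambda^{-(n+1)/q}\|F\|_p .$$
This completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AV} S.~Alesker and M.~Verbitsky, \emph{Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry}, J. Geom. Anal. \textbf{16} (2006).
\bibitem{Bar} B.~Barcelo, \emph{On the restriction of the Fourier transform to a conical surface}, Trans. Amer. Math. Soc. \textbf{292} (1985).
\bibitem{BHS} D.~Beltran, J.~Hickman and C.~D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE \textbf{13} (2020).
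\bibitem{Blo} Z.~B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. \textbf{41} (1993).
\bibitem{Bou} J.~Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. \textbf{1} (1991).
\bibitem{BG} J.~Bourgain and L.~Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011).
\bibitem{Chu} P.-h.~Chung, \emph{The sharp Fourier extension estimate for the sphere}, arXiv:2611.11060.
\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{Gro} D.~A. Grossman, \emph{Torsion-free path geometries and integrable second order ODE systems}, Selecta Math. \textbf{6} (2000).
\bibitem{GWZ} S.~Guo, H.~Wang and R.~Zhang, \emph{A dichotomy for H\"ormander-type oscillatory integral operators}, Invent. Math. \textbf{238} (2024).
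\bibitem{GHI} L.~Guth, J.~Hickman and M.~Iliopoulou, \emph{Sharp estimates for oscillatory integral operators via polynomial partitioning}, Acta Math. \textbf{223} (2019).
\bibitem{Hor} L.~H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973).
\bibitem{Kry} N.~V. Krylov, \emph{Controlled diffusion processes}, Springer, 1980.
\bibitem{Lee} S.~Lee, \emph{Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces}, J. Funct. Anal. \textbf{241} (2006).
\bibitem{Nad} A.~Nadjimzadah, \emph{Bourgain's condition, sticky Kakeya, and new examples}, preprint, 2025.
\bibitem{Nic} F.~Nicola, \emph{Slicing surfaces and Fourier restriction conjecture}, arXiv:0804.3696.
\bibitem{OAI} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, 25 October 2026.
\bibitem{OW} Y.~Ou and H.~Wang, \emph{A cone restriction estimate using polynomial partitioning}, arXiv:1704.05485.
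\bibitem{Pen} R.~Penrose, \emph{Nonlinear gravitons and curved twistor theory}, Gen. Relativity Gravitation \textbf{7} (1976).
\bibitem{Shao} S.~Shao, \emph{A note on the cone restriction conjecture in the cylindrically symmetric case}, Proc. Amer. Math. Soc. \textbf{137} (2009).
\bibitem{Ste} E.~M. Stein, \emph{Oscillatory integrals in Fourier analysis}, in Beijing lectures in harmonic analysis, Princeton University Press, 1986.
\bibitem{Tem} F.~Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.
\bibitem{Wan} X.~Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.
\bibitem{Wol} T.~Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. \textbf{153} (2001).
\end{thebibliography}

\end{document}
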